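\documentclass[10pt,a4paper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Product-form dispatching is nearly optimal on every compatibility graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $K$ heterogeneous servers and multiple customer types, each compatible with a subset of the servers. Our first main result characterises the workload-based dispatching rules that have a product-form stationary distribution when empty servers take exponential vacations: they are exactly the rules whose routing rates form a gradient. Our second main result determines the least mean delay achievable by any policy, up to factors polylogarithmic in $K$, for every compatibility graph, all rates and every load. The answer is a sum of M/M/1 formulas in which the spare capacity of a server is replaced by a minimum cut. For exponential service requirements, a product-form rule comes within a factor $O(\log^3K)$ of the best centralised preemptive policy that does not know these requirements. A second rule, which does not observe workloads and allows phase-type requirements, comes within a factor $O(\log^4K)$. Both rules can be computed in polynomial time. We apply the results to redundancy and matching models, and show that every system contains a compatibility graph of bounded average degree with nearly the same optimal delay.
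\end{abstract}

\section{Introduction}
Product-form distributions are the main source of exact results for queueing systems with many interacting parts. The classical examples are the networks of \cite{Jackson} and \cite{Kelly}. A younger family describes parallel servers with compatibility constraints, as found in data centres and call centres. It includes the multi-type customer and server model of \cite{VAW} and the order-independent queue of \cite{Krz}. Ayesta, Bodas, Dorsman and Verloop \cite{ABDV} joined these two models in the token-based central queue, which also covers redundancy and matching models.

These results evaluate one way of operating the system, namely first-come first-served (FCFS). They do not say how good that way is, and it can miss the optimum by a factor of the order of the number of servers (Section~\ref{sec:mmk}). The optimum itself is the value of a Markov decision problem whose dimension grows with the system. It is understood for special graphs and in certain limiting regimes. This leaves two basic questions. What is the least delay that a given compatibility graph allows? And how much is lost by insisting on a product form?

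We answer both questions up to polylogarithmic factors, for every graph and every load. Our first main result, Theorem~\ref{thm:pf}, supplies a large class of product forms. Suppose that customers are dispatched on arrival, on the basis of the workloads, and that empty servers take exponential vacations. The stationary density then has a product form if and only if the routing rates form a gradient. This is a continuous counterpart of the assignment condition of \cite{VAW,ABDV}. It leaves enough freedom to choose the stationary density first and read off the rule afterwards.

Our second main result, Theorem~\ref{thm:main}, identifies the optimal delay. Take a static allocation $f$ of the traffic, which sends work at rate $f_s$ to server $s$ of speed $\mu_s$. Random routing would keep $\sum_sf_s/(\mu_s-f_s)$ customers in the system. A dynamic policy does better, because a congested server can pass work to its neighbours, which can pass work to theirs. Let $\kappa_s(f)$ be the maximum flow from $s$ to the spare capacity of the whole system, in the undirected graph whose edge capacities are given by $f$. We show that the least possible mean number of customers is
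\[
\Gamma=\inf_f\sum_s\frac{f_s}{\kappa_s(f)},
\]
up to factors polylogarithmic in the number $K$ of servers. There is no additive error, and the factors do not depend on the rates, the load or the number of customer types. For exponential requirements, a product-form rule comes within a factor $O(\log^3K)$ of the optimum. This rule dispatches immediately and never preempts, whereas the optimum may keep a central queue, preempt, and move customers between servers. To the best of our knowledge, neither a formula nor an approximation guarantee of this kind was available for general compatibility graphs at arbitrary load. We do not obtain matching powers of $\log K$, although we show that some logarithmic gap is unavoidable for $\Gamma$.

Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:model} introduces the model. Section~\ref{sec:pf} derives the product form, which Section~\ref{sec:perf} uses to determine the optimal delay. Applications follow in Section~\ref{sec:app}, and two proofs are completed in the appendices.

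\section{Related work}\label{sec:related}
Product forms for FCFS systems with compatibilities are surveyed in \cite{GR}, and were extended to pass-and-swap queues in \cite{CD}. For routing based on queue lengths, the analogue of our gradient condition is the balance condition of \cite{BJP}. For a single server, stationary densities under workload-dependent arrival rates are given in \cite{BBBK}. The idea of obtaining a good policy from a product-form model appears in \cite{SWZ}, for switched networks.

Asymptotically optimal policies for a fixed system in heavy traffic are studied in \cite{HL,MS,BW}, under complete resource pooling, and recently in \cite{XSRG}. For many servers, \cite{WZS,RM} treat well-connected graphs and \cite{TX} treats expanders. Lower bounds for all policies are classically obtained from test functions, as in \cite{BPT}, and our Lemma~\ref{lem:cut} is of this kind.

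The work closest to our second result is that of Bansal and Feldheim \cite{BF} on balls and bins; see \cite{Oke} for recent refinements. On a $\Delta$-regular, $k$-edge-connected graph with $n$ bins, they keep the gap between the bins at $O((\Delta/k)\log^4n\log\log n)$, and they prove a lower bound of order $\Delta/k+\log n$. We borrow two ideas from them: assignment probabilities can be read as flows, and the flows should be chosen so that their effects decouple. Their model has identical bins and no service. In ours, idleness must be controlled, the speeds are arbitrary, the static allocation is itself a decision, and every server has its own connectivity. Our flows are built differently, from the arborescence packing theorem of \cite{BFJ} and a halving argument familiar from online Steiner trees \cite{IW}.

\section{Model description}\label{sec:model}

\emph{Customers and servers.\;} There is a set $\cS$ of $K$ servers, and server $s$ works at speed $\mu_s>0$. The customer types form a finite set $\cC$. Type $c$ arrives according to a Poisson process of rate $\lambda_c>0$ and can be served by the servers in $\cS_c\subseteq\cS$. Service requirements are independent with mean one, and their distribution may depend on the type. Let $h_c(a)$ be the hazard rate and $m_c(a)$ the mean residual requirement of a type-$c$ customer that has received $a$ units of service. We assume that both are bounded by a constant $R\ge1$. Exponential requirements have $R=1$, and every phase-type distribution satisfies the assumption for some $R$.
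\medskip

\emph{Policies.\;} A policy decides at each moment which compatible customer, if any, each server works on. A customer is served by at most one server at a time. A policy may idle, randomise, preempt, and resume service at another server, but it does not foresee future arrivals or their requirements. It is \emph{blind} if it learns about requirements only by observing service and completions. The system starts without customers. With $N(t)$ the number of customers and $W(t)$ their total remaining requirement, we put
\[
\bar N=\limsup_{T\to\infty}\frac1T\int_0^T\E N(t)\,dt,\qquad \bar W=\limsup_{T\to\infty}\frac1T\int_0^T\E W(t)\,dt.
\]
By Little's law, minimising $\bar N$ amounts to minimising the mean sojourn time. We write $N^*$ for the infimum of $\bar N$ over all blind policies.
\medskip

\emph{Dispatching rules.\;} Under a dispatching rule, each server has its own FCFS queue. The rule specifies state-dependent rates $r_{cs}\ge0$ with $\sum_{s\in\cS_c}r_{cs}=\lambda_c$, and an arriving type-$c$ customer joins server $s$ with probability $r_{cs}/\lambda_c$. The rule may also create \emph{dummy customers}, said to be of type $0$, at server $s$ at rate $r_{0s}$. These are not counted in $N$ or $W$. The total input rate of server $s$ is $\nu_s=\sum_{c\in\cC\cup\{0\}}r_{cs}$.
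\medskip

\emph{Allocations and connectivity.\;} An \emph{allocation} $f$ consists of numbers $f_{cs}\ge0$, vanishing unless $s\in\cS_c$, such that $\sum_sf_{cs}=\lambda_c$ and $f_s:=\sum_{c\in\cC}f_{cs}\le\mu_s$. We assume the usual stability condition that some allocation has $f_s<\mu_s$ for all $s$. Put $f_{0s}=\mu_s-f_s$. The undirected graph $\cG_f$ has nodes $\cC\cup\cS\cup\{0\}$, and an edge of capacity $f_{cs}$ between each $c\in\cC\cup\{0\}$ and each $s\in\cS$. We call $0$ the \emph{root}. For $A\subseteq\cC\cup\cS$, let $f(\partial A)$ be the total capacity of the edges with exactly one end in $A$. Define
\begin{equation}\label{eq:Gamma}
\kappa_s=\kappa_s(f)=\min_{A\ni s}f(\partial A),\qquad \Gamma(f)=\sum_{s\in\cS}\frac{f_s}{\kappa_s(f)},\qquad \Gamma=\inf_f\Gamma(f).
\end{equation}
Thus $\kappa_s$ is the maximum flow from $s$ to the root, and $\mu_s-f_s\le\kappa_s\le\mu_s$.
\medskip

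\emph{Flows.\;} A \emph{flow} $\psi$ assigns a signed amount $\psi(c,s)$, directed from $c$ to $s$, to each edge of $\cG_f$, and has zero net outflow at each node of $\cC$. Its net outflow at server $s$ is denoted by $\dv_s\psi$. If $|\psi|\le f$ on every edge, then
\begin{equation}\label{eq:rates}
r_{cs}=f_{cs}+\psi(c,s),\qquad c\in\cC\cup\{0\},
\end{equation}
are valid dispatching rates. They satisfy $0\le r_{cs}\le2f_{cs}$ and $\nu_s=\mu_s-\dv_s\psi$.
\medskip

\emph{Further notation.\;} Throughout, $L=1+\lceil\log_2K\rceil$. We write $\lambda(A)$ for the total arrival rate of the types in $A$, and $\mu(A)$ for the total speed of the servers in $A$.

\section{Product-form stationary distribution}\label{sec:pf}
In this section, requirements are exponential. Section~\ref{sec:balance} describes the workload process and its balance equation, and Section~\ref{sec:pfthm} determines when it has a product form.

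\subsection{Workload process and balance equation}\label{sec:balance}
A \emph{workload-based rule} is a dispatching rule with the following features. Dummy customers have exponential requirements and are served like all others. A server that becomes empty receives a dummy customer at once, which amounts to a vacation. Finally, the rates $r_{cs}$ are bounded measurable functions of the vector $X=(X_s)_{s\in\cS}$, where $X_s$ is the time that server $s$ needs to clear its queue. As under Join-the-Shortest-Work, the dispatcher therefore learns the requirement of a customer after dispatching it.

The process $X$ is Markov on $(0,\infty)^K$. Each coordinate decreases at unit rate. Coordinate $s$ jumps upwards by an exponential amount with mean $1/\mu_s$ at rate $\nu_s(X)$, and also whenever it reaches zero. By a \emph{product form} we mean a stationary density proportional to
\begin{equation}\label{eq:pf}
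p(x)=\Phi(x)\prod_{s\in\cS}e^{-\mu_sx_s},
\end{equation}
where $\Phi$ is positive and locally Lipschitz on $[0,\infty)^K$, and stays the same when the speeds are varied with $\nu$ held fixed.

Write $x^{s,y}$ for the vector $x$ with coordinate $s$ replaced by $y$. The balance equation for \eqref{eq:pf} is $\Psi=0$ almost everywhere, where
\begin{equation}\label{eq:balance}
\Psi=\sum_s(\partial_s\Phi-\nu_s\Phi)+\sum_s\mu_sB_s,\qquad
B_s(x)=\Phi(x^{s,0})+\int_0^{x_s}(\nu_s\Phi)(x^{s,y})\,dy-\Phi(x).
\end{equation}
The first two terms of $B_s$ account for jumps into $x$ caused by vacations and by arrivals, respectively.

\subsection{Product-form stationary distribution}\label{sec:pfthm}
\begin{condition}\label{cdn:grad}
A workload-based rule satisfies the gradient condition with respect to $\Phi$ if $\nu_s=\partial_s\log\Phi$ almost everywhere, for every $s\in\cS$.
\end{condition}

The assignment condition of \cite{VAW,ABDV} asks that a product of activation rates does not depend on the order of activation. Condition~\ref{cdn:grad} asks, in the same spirit, that the line integral of $\nu$ does not depend on the path.

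\begin{theorem}\label{thm:pf}
If Condition~\ref{cdn:grad} holds and \eqref{eq:pf} is integrable, then its normalisation is the unique stationary density of $X$. Conversely, if the normalisation of \eqref{eq:pf} is stationary for all $\mu$ in a non-empty open set, with $\nu$ and $\Phi$ fixed, then Condition~\ref{cdn:grad} holds.
\end{theorem}

\begin{proof}
Appendix~\ref{app:pf} shows that stationarity implies $\Psi=0$ almost everywhere, that the reverse implication holds when $\log\Phi$ is Lipschitz, and that there is at most one stationary distribution.

Under Condition~\ref{cdn:grad}, the function $\log\Phi$ is Lipschitz because $\nu$ is bounded. Moreover $\nu_s\Phi=\partial_s\Phi$, so both sums in \eqref{eq:balance} vanish almost everywhere. For the converse, note that $\Psi$ is affine in $\mu$. If it vanishes for $K+1$ affinely independent values of $\mu$, then each $B_s$ vanishes almost everywhere. Differentiating $B_s$ in $x_s$ gives $\partial_s\Phi=\nu_s\Phi$.
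\end{proof}

\section{Performance analysis}\label{sec:perf}
We now use this freedom to approach the best possible performance.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that the following statements hold for every system of Section~\ref{sec:model}.
\begin{enumerate}
\item[(i)] Every blind policy has $\bar N\ge\Gamma/(60RL)$.
\item[(ii)] If requirements are exponential, some workload-based rule satisfies Condition~\ref{cdn:grad} and has $\bar N\le C_0L^2\,\Gamma$.
\item[(iii)] Some blind dispatching rule has $\bar N\le C_0R^3L^3\,\Gamma$.
\end{enumerate}
In particular,
\[
\frac{\Gamma}{60RL}\le N^*\le C_0R^3L^3\,\Gamma .
\]
For rational input, the parameters of the rules in (ii) and (iii) can be computed in expected polynomial time.
\end{theorem}

Section~\ref{sec:lower} proves (i). Section~\ref{sec:ref} constructs the flows from which Sections~\ref{sec:pfrule} and~\ref{sec:blind} obtain (ii) and (iii). Section~\ref{sec:comp} deals with computation.

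\subsection{A lower bound for all policies}\label{sec:lower}
Fix a policy, blind or not, with $\bar N$ and $\bar W$ finite. In this subsection, an \emph{average} is a limit of expected time averages over $[0,T]$, along a sequence $T\to\infty$ that we refine as needed. Let $f_{cs}$ be the average rate at which server $s$ works on type $c$.

The function $\E W(t)$ grows at rate at most $\lambda(\cC)$, so $(\E W(T))^2\le2\lambda(\cC)\int_0^T\E W(t)\,dt=O(T)$. Hence $\sum_sf_{cs}=\lambda_c$, and $f$ is an allocation. There are never more busy servers than customers, so
\begin{equation}\label{eq:busy}
\sum_sf_s/\mu_s\le\bar N.
\end{equation}
For $A\subseteq\cC\cup\cS$, let $W_A(t)$ be the remaining requirement of the customers with types in $A$, and let $\bar W_A$ be its average.

\begin{lemma}\label{lem:cut}
If $A$ contains a server, then $f(\partial A)>0$. If moreover $\mu(A)\ge4f(\partial A)$, then $\bar W_A\ge\mu(A)/(16f(\partial A))$.
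\end{lemma}

\begin{proof}
Let $o(t)$ be the total speed of the servers in $A$ that are not working on a type in $A$. Let $i(t)$ be the total speed of the servers outside $A$ that are working on a type in $A$. Between arrivals, $W_A$ decreases at rate $\mu(A)-o(t)+i(t)$. The averages $\bar o$ and $\bar\imath$ satisfy
\[
\bar o+\bar\imath=f(\partial A),\qquad\lambda(A)=\mu(A)-\bar o+\bar\imath .
\]
Fix $\theta>0$, and let $y\le1$ be the average of $Y=e^{-2\theta W_A}$. By Jensen's inequality, a requirement $\xi$ satisfies $1-\E e^{-2\theta\xi}\le1-e^{-2\theta}\le2\theta/(1+\theta)$. The drift of $Y$ is therefore at least
\[
2\theta\Big(\mu(A)Y-o(t)-\frac{\lambda(A)}{1+\theta}Y\Big).
\]
Since $Y$ is bounded, its average drift is zero, and so $y\big((1+\theta)\mu(A)-\lambda(A)\big)\le(1+\theta)\bar o$. Substituting for $\lambda(A)$ and using $y\ge1-2\theta\bar W_A$, we obtain
\[
\theta\mu(A)\,(1-2\theta\bar W_A)\le\theta\mu(A)\,y\le(1+\theta)\bar o+\bar\imath\le(1+\theta)f(\partial A).
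\]
A small $\theta$ gives the first claim. For the second, take $\theta=4f(\partial A)/\mu(A)\le1$. Then $1-2\theta\bar W_A\le1/2$, that is, $\bar W_A\ge1/(4\theta)$.
\end{proof}

These bounds add up over disjoint sets. The next lemma shows that $L$ families of disjoint sets account for all of $\Gamma(f)$.

\begin{lemma}\label{lem:pack}
Every policy satisfies $\Gamma\le12\bar N+48L\bar W$.
\end{lemma}

\begin{proof}
We may assume that $\bar N$ and $\bar W$ are finite. By Lemma~\ref{lem:cut}, every $\kappa_s$ is positive. Let $\cB=\{s:\mu_s\ge12\kappa_s\}$. By \eqref{eq:busy}, the servers outside $\cB$ contribute at most $12\bar N$ to $\Gamma(f)$.

For $j\in\mathbb Z$, put $\cB_j=\{s\in\cB:2^j\le\kappa_s<2^{j+1}\}$. This set can be covered by subsets $A$ of $\cC\cup\cS$ with $f(\partial A)<2^{j+1}$. Let $\cA_j$ be such a cover with the least value of $\sum_A|A|$. Each member then meets $\cB_j$. The members are also disjoint. Indeed, undirected cuts satisfy
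\[
f(\partial(A\setminus B))+f(\partial(B\setminus A))\le f(\partial A)+f(\partial B),
\]
so one of two intersecting members could be replaced by its difference with the other. It follows that the families $\cA_j$ have at most $K$ members in total.

Now restrict $j$ to one residue class modulo $L$. For $A\in\cA_j$, obtain $A'$ by removing from $A$ all sets $B\in\cA_{j'}$ with $j'<j$ in this class. The sets $A'$ are pairwise disjoint. Each removed set has $f(\partial B)<2^{j-L+1}\le2^j/K$. It therefore contains no server of $\cB_j$, and $f(\partial A')\le2^{j+1}+2^j$. Hence
\[
\frac{\mu(A')}{f(\partial A')}\ge\sum_{s\in A\cap\cB_j}\frac{\mu_s}{3\kappa_s}\ge4 .
\]
By Lemma~\ref{lem:cut}, the sum of $\mu_s/\kappa_s$ over the sets $\cB_j$ in this class is at most $48\bar W$. Adding the $L$ classes and using $f_s\le\mu_s$ completes the proof.
\end{proof}

Under a blind policy, each customer present has conditional mean residual requirement at most $R$. Thus $\bar W\le R\bar N$, and Theorem~\ref{thm:main}(i) follows.

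\begin{remark}
Part (i) also applies to stationary workload-based rules. A customer with requirement $\xi$ that waits a time $w$ at server $s$ contributes $\xi w+\xi^2/(2\mu_s)$ to the integral of $W$, and $w+\xi/\mu_s$ to that of $N$. As $\xi$ is exponential and independent of $(w,s)$, the two have equal means. Hence $\bar W=\bar N$.
\end{remark}

\subsection{Reference servers}\label{sec:ref}
From now on, fix an allocation with $\Gamma(f)\le4\Gamma$. We would like every server $s$ to adjust its input by about $\kappa_s$. The servers cannot all exchange that much with the root, because they share the same cuts. We therefore let each server exchange work with a few better-connected \emph{reference servers}, which in turn refer to others. Put
\[
\theta_s=\frac{2^{\lfloor\log_2\kappa_s\rfloor}}{16L},\qquad\text{so that}\qquad\frac{\kappa_s}{32L}\le\theta_s\le\frac{\kappa_s}{16L}.
\]

\begin{lemma}\label{lem:ref}
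There are a substochastic matrix $P$ on $\cS$ and flows $\phi^v$, $v\in\cS$, with the following properties.
\begin{enumerate}
\item[(a)] $P$ is strictly triangular in some ordering of the servers, and $P(s,u)>0$ implies $\theta_u\ge\theta_s$.
\item[(b)] $\dv_s\phi^v=\theta_v\,(I-P)(v,s)$ for all $v,s\in\cS$, and $\sum_v|\phi^v|\le f/2$ on every edge.
\item[(c)] With $g=(I-P)^{-1}$ and $\beta_s=\sum_ug(s,u)\,\theta_s/\theta_u$, we have $\sum_sf_s\beta_s/\theta_s\le128L^2\,\Gamma(f)$.
\end{enumerate}
For rational $f$, they can be computed in expected polynomial time.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:ref}.
\end{proof}

The entry $g(s,u)\in[0,1]$ is the probability that the Markov chain with matrix $P$, started at $s$, visits $u$. By (a), $g(s,u)>0$ implies $\theta_u\ge\theta_s$.

\subsection{A nearly optimal product-form rule}\label{sec:pfrule}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
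Put $b_s=2(\beta_s+L)/\theta_s$ and $\zeta(x)=(I-P)(x-b)$. Thus $\zeta_s$ compares the excess workload of server $s$ with that of its reference servers. In state $x$, use the rates \eqref{eq:rates} with
\[
\psi=\sum_v\operatorname{sgn}(\zeta_v(x))\,\phi^v .
\]
By Lemma~\ref{lem:ref}(b), these rates are valid, and $\nu_s=\mu_s-\partial_sV$ almost everywhere, where $V(x)=\sum_v\theta_v|\zeta_v(x)|$. So Condition~\ref{cdn:grad} holds with $\log\Phi=\mu\cdot x-V$. By Theorem~\ref{thm:pf}, the stationary density is
\begin{equation}\label{eq:laplace}
\pi(x)\propto\prod_{v\in\cS}e^{-\theta_v|\zeta_v(x)|},\qquad x\in(0,\infty)^K .
\end{equation}
Let $Z_u$ be independent Laplace variables with densities $\frac12\theta_ue^{-\theta_u|z|}$, and let $\tilde X=b+gZ$. As $g$ is invertible, $\pi$ is the law of $\tilde X$ conditioned on $\tilde X>0$.

Fix $s$ and put $z_u=g(s,u)\theta_s/(2\theta_u)\in[0,1/2]$. For either sign,
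\[
\ln\E\, e^{\pm\theta_s(\tilde X_s-b_s)/2}=-\sum_u\ln(1-z_u^2)\le\frac43\sum_uz_u^2\le\frac23\sum_uz_u=\frac{\beta_s}3 .
\]
Markov's inequality gives $\Pro(\tilde X_s\le0)\le e^{-L}\le1/(2K)$. The conditioning event therefore has probability at least $1/2$. By Jensen's inequality,
\[
\E_\pi X_s\le b_s+\frac2{\theta_s}\Big(\frac{\beta_s}3+\ln2\Big)\le2b_s .
\]
Start the system with dummy work distributed according to $\pi$, so that $X$ is stationary. Real customers join server $s$ at a rate of at most $2f_s$, and they stay for a time $X_s$ plus their own service time. By Lemma~\ref{lem:ref}(c) and $\kappa_s\le\mu_s$,
\[
\bar N\le\sum_s2f_s\Big(2b_s+\frac1{\mu_s}\Big)\le8\,(128+32)L^2\,\Gamma(f)+2\Gamma(f).\qedhere
\]
\end{proof}

\begin{remark}
The dummy work need not be performed. If the dispatcher keeps track of $X$ while the servers skip the dummy customers, no real customer leaves later.
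\end{remark}

\subsection{A blind rule for general requirements}\label{sec:blind}
The same flows give a blind rule. It has no product form, so we analyse it in coordinates in which the flows decouple.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\cH=\{s:f_s\ge\mu_s/4\}$. Let $P_\cH$ be the restriction of $P$ to $\cH$, and put $g_\cH=(I-P_\cH)^{-1}$, so that $g_\cH\le g$ entrywise. Let $\chi^s$ be a flow of value $\kappa_s$ from $s$ to the root with $|\chi^s|\le f$, and put $\delta_s=\kappa_s/(2K)$.

\emph{The rule.} Dummy customers are now counted but not served, and a server works whenever it has a customer. For $s\in\cH$, let $U_s(t)$ be the sum of the mean residual requirements $m_c(a)$ of the customers at $s$. Let $A^0_s(t)$ be the number of dummy customers created at $s$, and $I_s(t)$ the time that $s$ has been idle. Define row vectors indexed by $\cH$ through
\[
q_s(t)=U_s(t)+A^0_s(t)-\mu_sI_s(t)+\delta_st,\qquad w(t)=q(t)\,g_\cH .
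\]
These are observable to a blind policy. Put $\omega_u=3R^3\sum_{v\in\cH}\mu_vg(v,u)$ and $\alpha_u=\theta_u/(3\omega_u)$, and note that $\alpha_u\le1/R$. The rule uses the rates \eqref{eq:rates} with
\[
\psi=\sum_{v\in\cH}\Big(\tanh(\alpha_vw_v)\,\phi^v+\frac{\chi^v}{2K}\Big),
\]
which satisfies $|\psi|\le f$.

\emph{Drift.} Real and dummy arrivals raise $q_s$ by one, at total rate $\nu_s\le2\mu_s$. While $s$ is busy, the term of $U_s$ for the customer in service changes continuously at rate $\mu_sm_c'=\mu_s(h_cm_c-1)$. At rate $\mu_sh_c$ that customer leaves, and $U_s$ drops by $m_c$. The net drift due to service is thus $-\mu_s$. While $s$ is idle, the term $-\mu_sI_s$ has the same drift. Hence the drift of $q_s$ is
\[
\nu_s-\mu_s+\delta_s=-\sum_{v\in\cH}\theta_v\tanh(\alpha_vw_v)\,(I-P_\cH)(v,s).
\]
Multiplying by $g_\cH$, we find that $w_u$ has drift $-\theta_u\tanh(\alpha_uw_u)$. Its jumps have size at most $R$. The sum of their squared sizes, weighted by their rates, is at most $\sum_{v\in\cH}(2+R^3)\mu_vg(v,u)^2\le\omega_u$.

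\emph{Fluctuations.} Fix $u\in\cH$, omit it from the notation, and let $Y=\cosh(\alpha w)$. For $|y|\le1$ we have $\cosh(z+y)-\cosh z-y\sinh z\le\frac32y^2\cosh z$. The drift of $Y$ is therefore at most
\[
-\alpha\theta\,(Y-1/Y)+\tfrac32\alpha^2\omega Y\le\alpha\theta\,(1-Y/2).
\]
All jump rates are bounded, so $Y$ is integrable. As $Y(0)=1$, we get $\E Y(t)\le2$ for all $t$. Put $\tau=1/(\alpha\theta)$. On an interval $[t_0,t_0+\tau]$, the process $Y(t)+(t_0+\tau-t)/\tau$ is a non-negative supermartingale with initial mean at most $3$. The probability that $|w|$ exceeds $z$ somewhere in this interval is thus at most $6e^{-\alpha z}$. Define
\[
M_u(t)=\sup_{0\le t'\le t}\Big(|w_u(t')|-\frac{\theta_u}{K^2}(t-t')\Big).
\]
Cutting $[0,t]$ backwards into intervals of length $\tau$ gives $\Pro(M_u(t)>z)\le\sum_{k\ge0}6e^{-\alpha_uz-k/K^2}\le12K^2e^{-\alpha_uz}$. Consequently,
\begin{equation}\label{eq:M}
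\E M_u(t)\le\frac{1+\ln(12K^2)}{\alpha_u}\le\frac{12L\,\omega_u}{\theta_u}.
\end{equation}

\emph{Queue lengths.} Suppose that $s\in\cH$ is busy at time $t$, and that its current busy period began at $t'$. Then
\[
U_s(t)\le q_s(t)-q_s(t'-)-\delta_s(t-t').
\]
We have $q=w(I-P_\cH)$. By Lemma~\ref{lem:ref}(a), we also have $\sum_{v\in\cH}(I+P_\cH)(v,s)\,\theta_v/K^2\le\theta_s/K\le\delta_s$. It follows that
\[
U_s(t)\le2\sum_{v\in\cH}(I+P_\cH)(v,s)\,M_v(t),
\]
which holds trivially if $s$ is idle. Summing over $s$ and using \eqref{eq:M}, we obtain
\[
\sum_{s\in\cH}\E U_s(t)\le48L\sum_{u\in\cH}\frac{\omega_u}{\theta_u}\le144R^3L\sum_{v\in\cH}\frac{\mu_v\beta_v}{\theta_v}\le576\cdot128\,R^3L^3\,\Gamma(f).
\]
A server $s\in\cH$ holds at most $U_s+1$ customers, and $1\le4f_s/\kappa_s$.

A server $s\notin\cH$ receives type $c$ at a rate of at most $2f_{cs}$. By thinning, its queue is dominated by an M/G/1 queue with load $\rho=2f_s/\mu_s<1/2$. Requirements have second moment at most $2R$, so the Pollaczek--Khinchine formula bounds the mean queue length by $\rho+R\rho^2/(1-\rho)\le4Rf_s/\kappa_s$. Adding the contributions of all servers proves (iii).
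\end{proof}

\subsection{Computation}\label{sec:comp}
It remains to find an allocation with $\Gamma(f)\le4\Gamma$ in polynomial time. Since $\mu_s-f_s\le\kappa_s\le\mu_s$, the function
\[
\tilde\Gamma(f)=\sum_s\Big(\frac{\mu_s}{\kappa_s(f)}-1+\frac{f_s}{\mu_s}\Big)
\]
satisfies $\Gamma(f)\le\tilde\Gamma(f)\le2\Gamma(f)$, term by term. It is convex, because each $\kappa_s$ is a minimum of affine functions of $f$.

Use linear programming to find an allocation $f^0$ with $f^0_s<\mu_s$ for all $s$. Choose an integer $J$ of polynomial size with $2^J\ge1+\tilde\Gamma(f^0)$. A minimiser of $\tilde\Gamma$ then has $\kappa_s/\mu_s\ge2^{-J}$ for all $s$. Let $\ell$ be the piecewise linear interpolant of $1/t-1$ at the points $1,2^{-1},\ldots,2^{-J}$. It is convex and lies between $1/t-1$ and $2(1/t-1)$. Now minimise $\sum_s(\ell(k_s/\mu_s)+f_s/\mu_s)$ over allocations $f$ and flows $\chi^s$ from $s$ to the root, subject to $|\chi^s|\le f$ and to $\chi^s$ having value $k_s\ge2^{-J}\mu_s$. This is a linear programme of polynomial size, and its solution has $\Gamma(f)\le2\min\tilde\Gamma\le4\Gamma$. The remaining parameters come from Lemma~\ref{lem:ref} and a matrix inversion. This completes the proof of Theorem~\ref{thm:main}.

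\section{Applications}\label{sec:app}
We first return to models treated in \cite{ABDV}, with exponential requirements. We then consider the design of the compatibility graph.

\subsection{The M/M/K queue}\label{sec:mmk}
In any system with unit speeds and total arrival rate $\rho K$, the cuts $\{s\}$ and $\cC\cup\cS$ give $\kappa_s\le\min\{1,K(1-\rho)\}$. For a single fully flexible type, the uniform allocation attains this bound, so
\begin{equation}\label{eq:mmk}
\Gamma=\max\{\rho K,\ \rho/(1-\rho)\}.
\end{equation}
This is the familiar order of the mean number of customers in the M/M/K queue.

With heterogeneous speeds, the FCFS model of \cite{VAW} can be far from optimal under every assignment rule. Take arrival rate one, one server of speed $2$, and $K-1\ge5$ servers of speed $K^{-2}$. The slow servers have a joint throughput $\tau\le1/K$, and the fast one is busy with probability $(1-\tau)/2$. An arrival that finds the fast server busy takes an idle slow server if there is one. So all slow servers are busy with probability at least $(1-\tau)/2-\tau\ge1/4$, and $\bar N\ge(K-1)/4$. Using only the fast server gives $\bar N=1$.

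\subsection{Redundancy models}\label{sec:red}
Every scheduling policy for a cancel-on-start system is a policy in our sense. Under cancel-on-completion with independent exponential copies, the servers that work on one customer add their speeds. If each customer has at most $d$ copies, the only change in Section~\ref{sec:lower} is that the right-hand side of \eqref{eq:busy} becomes $d\bar N$. Our dispatching rules remain available, which gives the following result.

\begin{corollary}\label{cor:coc}
In a cancel-on-completion system with at most $d$ independent exponential copies per customer, the infimum of $\bar N$ over blind policies lies between $\Gamma/(12d+48L)$ and $C_0L^3\Gamma$.
\end{corollary}

For bounded $d$, serving copies simultaneously can therefore improve the optimal delay by at most a polylogarithmic factor, on any graph and at any load.

As an example, let the types be the edges of a $\Delta$-regular, $k$-edge-connected graph on unit-speed servers, each with arrival rate $2\rho/\Delta$. Splitting each type equally gives $\kappa_s\ge\min\{K(1-\rho),\,1-\rho+k\rho/\Delta\}$. For the cycle, $\Gamma$ is thus given by \eqref{eq:mmk}, exactly as under full flexibility.

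\begin{remark}
The cycle shows that a factor of order $\log K$ is needed in the upper bounds of Theorem~\ref{thm:main}. Take $\rho=1-1/K$, so that $\Gamma=K-1$, and any blind policy with finite $\bar N$ and $\bar W$. Fix a server. Let $p_n$ be the average fraction of time with $n$ customers of its two types present, and let $\iota_n$ be the part of that time in which the server idles. Then $p_0=\iota_0$, and counting level crossings gives $p_{n+1}\le2p_n+\iota_{n+1}$. Hence $\sum_{n\le m}p_n\le2^{m+1}\sum_n\iota_n$. The idle fractions of all servers add up to one, so at least half of them are at most $2/K$. Taking $m=\lfloor\log_2K\rfloor-3$ shows that $N^*=\Omega(K\log K)$.
\end{remark}

\subsection{Matching models}
In a matching model, items of type $s$ arrive according to a Poisson process of rate $\mu_s$ and are lost unless a customer takes them. This is equivalent to the cancel-on-completion system \cite{AKRW}, so Corollary~\ref{cor:coc} applies with $d=\max_c|\cS_c|$.

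Theorem~\ref{thm:pf} also solves a version in which customers have preferences. Suppose that the arrival dates of the items are announced, and let $X_s$ be the time until the first unreserved item of type $s$. Each customer has an independent cost vector $\varepsilon$, whose law may depend on its type. The costs are integrable on $\cS_c$ and infinite elsewhere. On arrival, the customer reserves the first free item of the type that minimises $X_s+\varepsilon_s$. Then $X$ is the process of Section~\ref{sec:balance}, with lost items in the role of vacations.

For almost every $x$, the minimiser is almost surely unique, and the choice probabilities are the gradient of the expected minimum, as in discrete choice theory \cite{McF}. The stationary density is therefore proportional to
\[
\exp\Big(\sum_c\lambda_c\,\E_c\min_{s\in\cS_c}(x_s+\varepsilon_s)-\sum_s\mu_sx_s\Big),
\]
where $\E_c$ refers to the costs of type $c$. This is integrable, because the first sum is at most $\sum_sf_sx_s$ plus a constant for every allocation $f$. Zero costs give FCFS matching.

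\subsection{Sparse flexibility}
The principle that a little flexibility is almost as good as a lot goes back to \cite{JG}. Formula \eqref{eq:Gamma} gives a version of it for delay that holds for every system and every load.

\begin{corollary}
The compatibility graph of every system has a subgraph with $O(|\cC|+K)$ edges on which a blind dispatching rule achieves $\bar N=O(R^4L^4)\,N^*$, where $N^*$ is the optimum of the original system.
\end{corollary}

\begin{proof}
Every weighted graph on $n$ nodes has a reweighted subgraph with $O(n)$ edges, the same weighted degrees, and all cut capacities within a factor of two of the original ones \cite{JRT,LWZ}. Apply this to the edges of $\cG_f$ between $\cC$ and $\cS$, where $\Gamma(f)\le4\Gamma$. As the degrees are preserved, the new weights form an allocation $f'$ with $f'_s=f_s$. Moreover $\kappa_s(f')\ge\kappa_s(f)/2$, so $\Gamma(f')\le8\Gamma$. The construction of Section~\ref{sec:blind} for $f'$ uses only edges of the subgraph. Comparing its bound with Theorem~\ref{thm:main}(i) gives the claim.
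\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKRW} I. Adan, I. Kleiner, R. Righter and G. Weiss. FCFS parallel service systems and matching models. \emph{Performance Evaluation}, 127--128, 2018.
\bibitem{ABDV} U. Ayesta, T. Bodas, J.L. Dorsman and I.M. Verloop. A token-based central queue with order-independent service rates. arXiv:1902.02137, 2019.
\bibitem{BFJ} J. Bang-Jensen, A. Frank and B. Jackson. Preserving and increasing local edge-connectivity in mixed graphs. \emph{SIAM Journal on Discrete Mathematics}, 8, 1995.
\bibitem{BF} N. Bansal and O. Feldheim. The power of two choices in graphical allocation. \emph{Proceedings of STOC}, 2022.
\bibitem{BBBK} R. Bekker, S.C. Borst, O.J. Boxma and O. Kella. Queues with workload-dependent arrival and service rates. \emph{Queueing Systems}, 46, 2004.
\bibitem{BW} S.L. Bell and R.J. Williams. Dynamic scheduling of a parallel server system in heavy traffic with complete resource pooling: asymptotic optimality of a threshold policy. \emph{Electronic Journal of Probability}, 10, 2005.
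\bibitem{BPT} D. Bertsimas, I.C. Paschalidis and J.N. Tsitsiklis. Optimization of multiclass queueing networks: polyhedral and nonlinear characterizations of achievable performance. \emph{Annals of Applied Probability}, 4, 1994.
\bibitem{BJP} T. Bonald, M. Jonckheere and A. Prouti\`ere. Insensitive load balancing. \emph{Proceedings of ACM SIGMETRICS/Performance}, 2004.
\bibitem{CD} C. Comte and J.L. Dorsman. Pass-and-swap queues. \emph{Queueing Systems}, 98, 2021.
\bibitem{GR} K. Gardner and R. Righter. Product forms for FCFS queueing models with arbitrary server-job compatibilities: an overview. \emph{Queueing Systems}, 96, 2020.
\bibitem{HL} J.M. Harrison and M.J. L\'opez. Heavy traffic resource pooling in parallel-server systems. \emph{Queueing Systems}, 33, 1999.
\bibitem{IW} M. Imase and B.M. Waxman. Dynamic Steiner tree problem. \emph{SIAM Journal on Discrete Mathematics}, 4, 1991.
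\bibitem{Jackson} J.R. Jackson. Networks of waiting lines. \emph{Operations Research}, 5, 1957.
\bibitem{JRT} A. Jambulapati, V. Reis and K. Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{Proceedings of SODA}, 2024.
\bibitem{JG} W.C. Jordan and S.C. Graves. Principles on the benefits of manufacturing process flexibility. \emph{Management Science}, 41, 1995.
\bibitem{Kelly} F.P. Kelly. \emph{Reversibility and Stochastic Networks}. Wiley, 1979.
\bibitem{Krz} A.E. Krzesinski. Order independent queues. In \emph{Queueing Networks: A Fundamental Approach}. Springer, 2011.
\bibitem{LWZ} L.C. Lau, R. Wang and H. Zhou. Spectral sparsification by deterministic discrepancy walk. \emph{Proceedings of SOSA}, 2025.
\bibitem{MS} A. Mandelbaum and A.L. Stolyar. Scheduling flexible servers with convex delay costs: heavy-traffic optimality of the generalized $c\mu$-rule. \emph{Operations Research}, 52, 2004.
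\bibitem{McF} D. McFadden. Econometric models of probabilistic choice. In \emph{Structural Analysis of Discrete Data with Econometric Applications}. MIT Press, 1981.
\bibitem{Oke} O. Okechukwu. Sharper bounds for graphical two-choice allocation. arXiv:2611.01369, 2026.
\bibitem{PS} I. Post and C. Swamy. Linear programming-based approximation algorithms for multi-vehicle minimum latency problems. \emph{Proceedings of SODA}, 2015.
\bibitem{RM} D. Rutten and D. Mukherjee. Load balancing under strict compatibility constraints. arXiv:2008.07562, 2020.
\bibitem{SWZ} D. Shah, N.S. Walton and Y. Zhong. Optimal queue-size scaling in switched networks. \emph{Annals of Applied Probability}, 24, 2014.
\bibitem{TX} J.N. Tsitsiklis and K. Xu. Flexible queueing architectures. \emph{Operations Research}, 65, 2017.
\bibitem{VAW} J. Visschers, I. Adan and G. Weiss. A product form solution to a system with multi-type jobs and multi-type servers. \emph{Queueing Systems}, 70, 2012.
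\bibitem{WZS} W. Weng, X. Zhou and R. Srikant. Optimal load balancing in bipartite graphs. arXiv:2008.08830, 2020.
\bibitem{XSRG} R. Xie, Z. Scully, R. Righter and I. Grosof. Optimal scheduling in generalized switch in heavy traffic. arXiv:2609.17735, 2026.
\end{thebibliography}

\appendix
\section{Completion of the proof of Theorem~\ref{thm:pf}}\label{app:pf}
Let $D$ denote differentiation in the direction $\one=(1,\ldots,1)$, and put
\[
J_sF(x)=\int_0^\infty F(x+ye_s)\,\mu_se^{-\mu_sy}\,dy,\qquad\cL F=-DF+\sum_s\nu_s(J_sF-F).
\]
A \emph{test function} is a bounded measurable $F$ with two properties. It is Lipschitz along the lines parallel to $\one$, with a common constant. And its limit along such a line, at a boundary point $x$ whose only zero coordinate is $x_s$, equals $J_sF(x)$.

Suppose that $F$ has bounded support, or that $p$ is integrable and $\log\Phi$ is Lipschitz. In the latter case, $|Dp|$ is bounded by a multiple of $p$. Integration by parts along the lines gives
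\[
-\int p\,DF=\int F\,Dp+\sum_s\int_{\{x_s=0\}}p\,J_sF=\int F(x)e^{-\mu\cdot x}\sum_s\big(\partial_s\Phi(x)-\mu_s\Phi(x)+\mu_s\Phi(x^{s,0})\big)\,dx .
\]
By Fubini's theorem, $\int p\,\nu_sJ_sF=\int F(x)e^{-\mu\cdot x}\mu_s\int_0^{x_s}(\nu_s\Phi)(x^{s,y})\,dy\,dx$. Together, these identities yield
\begin{equation}\label{eq:adjoint}
\int p\,\cL F=\int F(x)\,e^{-\mu\cdot x}\,\Psi(x)\,dx .
\end{equation}

\paragraph{Balance implies stationarity.} Assume that $\Psi=0$ almost everywhere, that $\log\Phi$ is Lipschitz, and that $p$ has been normalised. For a bounded continuous $H$ and $z>0$, let $F(x)=\E_x\int_0^\infty e^{-zt}H(X(t))\,dt$. Conditioning on the first jump of $X$ shows that $F$ is a test function and that $zF-\cL F=H$ almost everywhere. By \eqref{eq:adjoint}, $z\int pF=\int pH$. The right-continuous function $t\mapsto\E_pH(X(t))$ thus has the Laplace transform of the constant $\int pH$, and so equals it.

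\paragraph{Stationarity implies balance.} Let $F(x)=\prod_sF_s(x_s)$, where each $F_s$ is smooth with compact support in $[0,\infty)$ and satisfies $F_s(0)=\int F_s(y)\mu_se^{-\mu_sy}\,dy$. This is a test function, and vacations cause jumps of $F(X)$ with mean zero. Dynkin's formula and stationarity give $\int p\,\cL F=0$, so the right-hand side of \eqref{eq:adjoint} vanishes. Any smooth function with compact support in $(0,\infty)$ is a bounded pointwise limit of such functions $F_s$, obtained by adding a shrinking bump at zero. Since $\Psi$ is locally bounded, the right-hand side of \eqref{eq:adjoint} vanishes for products of these functions too. Hence $\Psi=0$ almost everywhere.

\paragraph{Uniqueness.} Generate the arrivals by thinning a Poisson process of constant rate $\bar\nu$. If this process has no point in $[0,t]$ and $t>\max_sX_s(0)$, then the coordinates of $X(t)$ are independent and exponential with rates $\mu_s$. Every stationary distribution therefore dominates a positive multiple of this product law. If there were two stationary distributions, the normalised positive and negative parts of their difference would be stationary and mutually singular, which is impossible. \qed

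\section{Proof of Lemma~\ref{lem:ref}}\label{app:ref}
We use the following theorem of \cite{BFJ}, made polynomial for weighted graphs in \cite{PS}. Consider a rooted directed graph with integer arc capacities, in which the incoming capacity of every non-root node is at least its outgoing capacity. For any integer $k\ge1$, there are arborescences directed away from the root, not necessarily spanning, with weights summing to $k$ and with two properties. The total weight of those using an arc is at most its capacity. The total weight of those containing a node is at least the minimum of $k$ and the maximum flow from the root to that node.

Replace each edge of $\cG_f$ by two opposite arcs, and take $k$ large. After scaling, we obtain trees $T_i$ in $\cG_f$ that contain the root, and weights $\gamma_i>0$, such that
\begin{equation}\label{eq:trees}
\sum_{i:\,e\in T_i}\gamma_i\le2f_e\quad\text{for every edge }e,\qquad k_s:=\sum_{i:\,s\in T_i}\gamma_i\ge\kappa_s\quad\text{for every server }s.
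\end{equation}
Irrational capacities are handled by approximation and compactness, as there are finitely many trees.

\paragraph{Construction.} Give the servers independent uniform labels. Order them by decreasing $\theta_s$, break ties by increasing label, and place the root before all of them. Write $u\prec s$ if $u$ comes before $s$.

For each $i$, traverse $T_i$ depth-first from the root. List the root and the servers of $T_i$ in the order of their first visits. Consecutive entries of this list are joined by a \emph{segment} of the traversal, and all segments together use each edge at most twice. For a server $s\in T_i$, let $p_i(s)$ be the entry nearest to $s$ in the list among those that precede $s$ in $\prec$, with ties broken to the left. The \emph{route} of $s$ in $T_i$ follows the segments from $s$ to $p_i(s)$. For $s,u\in\cS$, define
\[
P(s,u)=\sum_{i:\,p_i(s)=u}\gamma_i/k_s .
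\]
Let $\phi^s$ send an amount $\theta_s\gamma_i/k_s$ along the route of $s$ in each tree $T_i$ that contains $s$. Property (a) and the first half of (b) hold by construction.

\paragraph{Capacities.} Fix a segment of $T_i$, and consider the servers on one side of it whose routes cross it. For such a server $s$, let $a(s)\in[1,K]$ be its distance in the list to the first entry on the other side. Let $s\prec s'$ be two of these servers. The entry $p_i(s')$ lies on the other side and is no farther from $s'$ than $s$ is. Hence $a(s')\le|a(s)-a(s')|$, which forces $a(s)\ge2a(s')$. There are therefore at most $L$ such servers on each side.

It follows that the routes in $T_i$ use each of its edges at most $4L$ times. Each route carries at most $\gamma_i/(16L)$. By \eqref{eq:trees}, we conclude that $\sum_v|\phi^v|\le f/2$ on every edge.

\paragraph{Depth.} Independently of the labels, choose for each server $u$ a tree $i(u)$ containing it, with probabilities $\gamma_i/k_u$. Given the labels, the sequence that starts at $s$ and moves from $u$ to $p_{i(u)}(u)$ is a Markov chain with matrix $P$, stopped at the root. This is because no server is visited twice.

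Generate this sequence while revealing labels only when they are needed. At the current server $u$, inspect the entries of list $i(u)$ in order of distance from $u$, until one is found that precedes $u$. The starting server counts as inspected. By induction, each visited server precedes all entries inspected before it.

Fix a value of $\theta$, and consider the servers with this value in the order of their first inspection. The next entry to be inspected is determined by what has already been revealed. The labels of these servers are therefore successive terms of an independent uniform sequence. The $n$-th of them is visited only if its label is the smallest of the first $n$, which has probability at most $1/n$. So the expected number of visited servers with this value is at most $1+\ln K\le L$.

The values that can be visited from $s$ are $\theta_s,2\theta_s,4\theta_s,\ldots$, and hence $\E\beta_s\le2L$. Since $1/\theta_s\le32L/\kappa_s$, the sum in (c) has mean at most $64L^2\Gamma(f)$. By Markov's inequality, (c) holds with probability at least $1/2$. It can be checked in polynomial time, so redrawing the labels until it holds takes expected polynomial time. \qed

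\end{document}
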